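# The annihilator of the Lefschetz class over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class $\mathbb L$ of the affine line is a zero divisor in the Grothendieck ring of varieties over every field. We also remove the hypothesis on the ground field from Zakharevich's theorems on its annihilator. The main tool is a measure of Larsen–Lunts type in positive characteristic, constructed without resolution of singularities or weak factorization.

## 1. Introduction

A variety is a reduced separated scheme of finite type over a field $k$. Let $K_0(\mathrm{Var}_k)$ be the Grothendieck ring of varieties and $\mathbb L=[\mathbb A^1]$. Let $\psi_n\colon K_0(\mathrm{Var}_k^{\le n})\to K_0(\mathrm{Var}_k)$ be the map from the group defined using only varieties of dimension at most $n$.

### Known results

In characteristic zero, Larsen and Lunts [LL] used weak factorization to identify $K_0(\mathrm{Var}_k)/(\mathbb L)$ with the free abelian group on stable birational classes. Borisov [Bo] used this to prove that $\mathbb L$ is a zero divisor. Shinder–Zhang [SZ] and Lin–Shinder [LS] later gave examples involving curves of genus one.

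Zakharevich [Za, Theorems C and D] proved two statements for "convenient" fields:

- If $\mathbb L$ is a zero divisor, then some $\psi_n$ is not injective.
- Every element of $\operatorname{Ann}(\mathbb L)$ has the form $[X]-[Y]$, where $X\times\mathbb A^1$ and $Y\times \mathbb A^1$ are not piecewise isomorphic.

Only fields of characteristic zero are known to be convenient. Burke [Bu] has since rederived the structural results of [LL] and [Za] from an involution on a graded Grothendieck ring, again in characteristic zero.

In characteristic $p$, the birational maps of [LS] show that some $\psi_n$ is not injective when $k$ is infinite. They also give identities $\mathbb L([X]-[Y])=0$. What has been missing is a way to prove $[X]\ne[Y]$. Cohomological measures send $\mathbb L$ to a non-zero-divisor and therefore vanish on $\operatorname{Ann}(\mathbb L)$. This applies to those of [Na] and to the recent ones of [AnSS], which assume resolution of singularities. To my knowledge, it was not known for any field of positive characteristic whether $\mathbb L$ is a zero divisor.

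### New results

**Theorem 1.** *Over every field $k$ there are smooth projective connected surfaces $S_i,S_i'$, for $i\ge1$, such that*
$$\mathbb L\,([S_i]-[S_i'])=0$$
*and the classes $[S_i]-[S_i']$ are linearly independent in $K_0(\mathrm{Var}_k)/(\mathbb L)$. Thus $\mathbb L$ is a zero divisor, and $\operatorname{Ann}(\mathbb L)$ has infinite rank.*

The surfaces are abelian surfaces over finite extensions of $k$.

**Theorem 2.** *Let $k$ be any field.*

(a) *The map $\psi_n$ is not injective for any $n\ge3$.*

(b) *Every element of $\operatorname{Ann}(\mathbb L)$ can be written as $[X]-[Y]$ so that, for every $m\geq1$, the varieties $X\times\mathbb A^m$ and $Y\times\mathbb A^m$ have the same class but are not piecewise isomorphic.*

(c) *The concluding conjecture of [Za] holds as stated there. If $[X]=[Y]$, there are $X',Y'$ with $[X']\ne[Y']$ and $[X'\times\mathbb A^1]=[Y'\times\mathbb A^1]$ such that $X\sqcup(X'\times\mathbb A^1)$ and $Y\sqcup(Y'\times\mathbb A^1)$ are piecewise isomorphic.*

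Theorem 2 is elementary once the surfaces of Theorem 1 are available. The difficult point is the nonvanishing in Theorem 1, which comes from the next theorem.

Let $k$ be perfect. Call two irreducible varieties *inseparably birational* if the perfect closures of their function fields are $k$-isomorphic. An irreducible $n$-fold is *uniruled* if it is rationally dominated by $Y\times\mathbb P^1$ with $\dim Y=n-1$. This depends only on its inseparable birational class. Let $\mathcal N_n$ be the set of such classes of non-uniruled $n$-folds.

Let $\mathrm{Sm}$ be the category of smooth irreducible varieties. Let $\mathcal C$ be its localization at the following maps:

- dominant morphisms inducing a purely inseparable (possibly trivial) extension of function fields;
- projections $U\times\mathbb A^1\to U$.

Let $\mathcal T$ be the set of isomorphism classes in $\mathcal C$. For an irreducible variety $X$, write $\langle X\rangle\in\mathcal T$ for the class of its smooth locus.

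**Theorem 3.** *Let $k$ be a perfect field.*

(a) *There is an additive map $\mu\colon K_0(\mathrm{Var}_k)/(\mathbb L)\to\mathbb Z[\mathcal T]$ with $\mu([X])=\langle X\rangle$ for every smooth proper irreducible $X$.*

(b) *For each $n$ there is an additive map $\nu_n\colon K_0(\mathrm{Var}_k)/(\mathbb L)\to\mathbb Z[\mathcal N_n]$ that sends every variety of dimension at most $n$ to the sum of its non-uniruled $n$-dimensional components.*

In particular, irreducible non-uniruled $n$-folds with the same class modulo $\mathbb L$ are inseparably birational. No smoothness or properness is needed. We also obtain a characteristic $p$ version of the Larsen–Lunts counterexample to rationality of Kapranov's zeta function.

**Corollary 4.** *Let $C/\mathbb F_p$ be a smooth projective geometrically connected curve of $p$-rank at least $2$. Let $X=C\times C$ and $\operatorname{char}k=p$. No polynomial with constant term $1$ multiplies $\sum_n[\mathrm{Sym}^nX_k]t^n\in K_0(\mathrm{Var}_k)[[t]]$ into a polynomial.*

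We do not prove that all fields are convenient, or that $\mu$ is an isomorphism. Our measures do not detect purely inseparable phenomena.

### Method

Every additive-group-valued presheaf on $\mathcal C$ extends to a sheaf on all varieties, by Temkin's inseparable local uniformization. We show that this sheaf has no higher cohomology on smooth varieties (Theorem 5.2). This replaces weak factorization, and it reduces to a computation on the projective line over a valuation ring. Every variety then defines a perfect complex of $\mathcal C$-modules. The measure $\mu$ is obtained from a Hattori–Stallings trace of its Euler characteristic.

The category $\mathcal C$ is a variant of the birational category of Kahn and Sujatha [KS]. The Euler characteristic is modelled on the weight complex of Gillet and Soulé [GS]. Testing descent on valuation rings follows [GK] and [EHIK].

## 2. Modules and sheaves

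In §§2–6 the field $k$ is perfect. In characteristic zero, perfection and Frobenius are read as the identity.

Let $\mathrm{Sch}$ be the category of separated $k$-schemes of finite type. Let $\mathcal V$ be the category of henselian valuation rings containing $k$ whose fraction field is perfect. Perfect fields are included, and the morphisms are all $k$-algebra maps.

We use the following form of Temkin's theorem [Te, Theorem 1.3.2]. Let $O\supset k$ be a valuation ring of a finitely generated field $K/k$, and let $A\subset O$ be a finitely generated $k$-algebra with fraction field $K$. Then there are a finite purely inseparable extension $K'/K$ and a smooth $k$-algebra $A'$ with $A\subset A'\subset O'$, where $O'$ is the extension of $O$ to $K'$. Consequently, **every $V\in\mathcal V$ is the directed union of its smooth $k$-subalgebras.**

A *module* is a functor $M\colon\mathcal C^{op}\to\mathrm{Ab}$. For $V\in\mathcal V$, put $M(V)=\varinjlim M(\operatorname{Spec}A)$, where $A$ runs over these subalgebras. This is functorial in $V$ and commutes with directed unions. The definition of $\mathcal C$ gives
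$$M(V)\cong M(\operatorname{Frac}V),\qquad M(U)\cong M(k(U)^{\rm perf}),\qquad M(K)\cong M(K(t)^{\rm perf}) \tag{1}$$
for $U\in\mathrm{Sm}$ and perfect fields $K/k$.

Give $\mathrm{Sch}$ the topology $\tau$ whose covers are the finite families that are jointly surjective on $V$-points for all $V\in\mathcal V$. Each $V$ defines a point of this site, with stalk $\mathcal F_V=\varinjlim_{\operatorname{Spec}V\to X}\mathcal F(X)$. The free abelian sheaf $\mathbb Z[X]$ has stalk $\mathbb Z[X(V)]$.

**Lemma 2.1.** *These stalks detect exactness. Every $X\in\mathrm{Sch}$ has a $\tau$-cover by objects of $\mathrm{Sm}$.*

*Proof.* We claim that any family $\{U_i\to X\}_{i\in I}$ that is jointly surjective on all $V$-points contains a finite cover. Otherwise, for each finite $J\subset I$, choose $x_J\in X(V_J)$ lifting to no $U_j$ with $j\in J$. Take an ultrafilter containing all the sets $\{J:i\in J\}$.

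The ultraproduct $V$ of the $V_J$ lies in $\mathcal V$. For $Y\in\mathrm{Sch}$, the set $Y(V)$ is the ultraproduct of the $Y(V_J)$, because the rings are local and $Y$ is finitely presented. So $(x_J)$ lifts to no $U_i$, a contradiction.

For the first assertion, apply the claim to the maps on which a section with zero stalks vanishes. For the second, apply it to all maps from smooth varieties, using Temkin's theorem. ∎

**Lemma 2.2.** *There is an exact functor $M\mapsto\widetilde M$ from modules to $\tau$-sheaves with $\widetilde M(U)=M(U)$ for $U\in\mathrm{Sm}$, and $\widetilde M_V=M(V)$.*

*Proof.* Let $\widetilde M(X)$ be the group of natural transformations $X(-)\to M(-)$ of set-valued functors on $\mathcal V$. This is a sheaf by the definition of a cover. By (1), a section is determined by its values at the points $\operatorname{Spec}\kappa(x)^{\rm perf}\to X$.

For $U\in\mathrm{Sm}$, the composite $M(U)\to\widetilde M(U)\to M(k(U)^{\rm perf})$ is bijective. We show that the second map is injective. Let $u\in U$. A regular system of parameters gives a valuation ring of $k(U)$ dominating $\mathcal O_{U,u}$, with residue field $\kappa(u)$. Let $V$ be the perfection of its henselization. A section vanishing at the generic point vanishes on $\operatorname{Frac}V$, hence on $V$, hence at $u$.

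Thus $\widetilde M(U)=M(U)$. Temkin's theorem gives the formula for the stalks, and exactness follows. ∎

### Cohomology

For an abelian sheaf $\mathcal F$, choose an injective resolution $I^\bullet$. For a quasi-compact separated $k$-scheme $Y$, put
$$F(Y)=\varinjlim_{Y\to X,\ X\in\mathrm{Sch}}I^\bullet(X).$$
Write $H^*(Y)$ for its cohomology. For a subscheme $Z$, write $H^*(Y,Z)$ for the cohomology of the homotopy fibre of $F(Y)\to F(Z)$. By construction, $F$ is *continuous*: it turns cofiltered limits with affine transition maps into colimits.

Call $Y$ *admissible* if it is separated and of finite type over a valuation $k$-algebra of finite rank. Its underlying space is then noetherian and finite-dimensional. For a morphism $f\colon Y'\to Y$ of admissible schemes and a closed $Z\subset Y$, we have two excision properties.

**(N)** If $f$ is étale and an isomorphism over $Z$, then $H^*(Y,Y\setminus Z)\cong H^*(Y',Y'\setminus f^{-1}Z)$.

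**(P)** If $f$ is proper and a universal homeomorphism over $Y\setminus Z$, then $H^*(Y,Z)\cong H^*(Y',f^{-1}Z)$.

In $\mathrm{Sch}$, both are checked on stalks. For (N), a $V$-point with closed point in $Z$ lifts uniquely because $V$ is henselian. For (P), a $V$-point not contained in $Z$ has its generic point outside $Z$. It lifts uniquely because $\operatorname{Frac}V$ is perfect and $f$ is proper. Hence
$$\mathbb Z[Y']/\mathbb Z[f^{-1}Z]\cong\mathbb Z[Y]/\mathbb Z[Z]. \tag{2}$$

The general case follows by continuity and noetherian approximation. For (P), first write $Y'$ and $Z$ as limits of finitely presented proper $Y$-schemes along closed immersions [St, Tag 09ZR]. Their underlying spaces stabilize because they are noetherian. This reduces us to finitely presented data, which descend to $\mathrm{Sch}$.

Property (P) shows that scheme structures on closed subsets are irrelevant. It also gives $H^*(O)=H^*(O^{\rm perf})$ for every domain $O\supset k$. In particular, for a henselian valuation ring $O\supset k$,
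$$H^0(O)=\mathcal F_{O^{\rm perf}},\qquad H^i(O)=0\quad(i>0). \tag{3}$$

**Lemma 2.3.** *For $X\in\mathrm{Sch}$ and any abelian sheaf $\mathcal F$, we have $H^i_\tau(X,\mathcal F)=0$ for $i>\dim X$.*

*Proof.* The topology $\tau$ is finer than the cdh topology. Henselian valuation rings form a conservative family of cdh points [GK]. By (3), the higher direct images of $\mathcal F$ on the cdh site vanish. Finally, $X$ has cdh cohomological dimension at most $\dim X$ [SV, §12]. ∎

## 3. Valuation rings and modifications

In §§3–5, fix a module $M$ and take coefficients in $\widetilde M$.

**Lemma 3.1.** *Let $O\supset k$ be a valuation ring of finite rank with fraction field $E$. Then $H^*(O)\cong H^*(E)$, and this is $M(E^{\rm perf})$ in degree zero.*

*Proof.* For henselian $O$, use (1) and (3). In general we induct on the rank. Let $\mathfrak q$ be the largest nonmaximal prime. The henselization $O^h$ is a valuation ring with the same value group. By (N) and continuity,
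$$H^*(O,O_{\mathfrak q})\cong H^*(O^h,O^h\otimes_OO_{\mathfrak q}).$$
The right side vanishes by the henselian case and induction. So $H^*(O)=H^*(O_{\mathfrak q})=H^*(E)$. ∎

A *modification* is a proper birational morphism of integral schemes.

**Lemma 3.2.** *Let $Y$ be integral and admissible, with function field $E$. Then $\varinjlim H^*(Y')\cong H^*(E)$, where $Y'$ runs over the modifications of $Y$.*

*Proof.* By (N) and the Brown–Gersten theorem [BG], there are spectral sequences
$$H^a_{\rm Zar}(Y',\mathcal H^b)\Rightarrow H^{a+b}(Y'),\qquad \mathcal H^b_y=H^b(\mathcal O_{Y',y}).$$
The colimit of their $E_2$-terms is the cohomology of the limit sheaves on the Riemann–Zariski space $\varprojlim Y'$ [St, Tag 0A37]. This space is irreducible, and its local rings are valuation rings of $E$ of finite rank.

By Lemma 3.1, the limit sheaves vanish for $b>0$. For $b=0$, the limit sheaf is constant with value $H^0(E)$. A constant sheaf on an irreducible space is flasque. ∎

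## 4. Models of the projective line

Let $V\in\mathcal V$ have finite rank and fraction field $K$. A *model* is a modification $\mathcal X\to\mathbb P^1_V$. Its generic fibre is $\mathbb P^1_K$, and $\infty$ extends to a section $\sigma$.

Call $\mathcal X$ *cellular* if every fibre has a filtration by closed subsets
$$\{\sigma(\mathfrak p)\}=Z_0\subset Z_1\subset\dots\subset Z_m=\mathcal X_{\mathfrak p}$$
with the following property. Each $Z_n\setminus Z_{n-1}$ is the target of a finite universal homeomorphism from a finite disjoint union of affine lines over finite extensions of $\kappa(\mathfrak p)$.

**Proposition 4.1.** *Every model $\mathcal X_0$ is dominated by a cellular model.*

*Proof.* Let $L/K$ be finite Galois with group $\Gamma$, and let $W$ be the integral closure of $V$ in $L$. Since $V$ is henselian, $W$ is a valuation ring and $\operatorname{Spec}W\to\operatorname{Spec}V$ is bijective.

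A *coordinate* is a polynomial of degree one in $L[t]$. For a finite $\Gamma$-stable set $\Delta$ of coordinates containing $t$, let $Y=Y_{L,\Delta}$ be the reduced closure of $\mathbb P^1_L$ in $(\mathbb P^1_W)^\Delta$. This is Mumford's join of models of the line. The group $\Gamma$ acts on $Y$ over $V$.

*Step 1: the fibres of $Y$.* Fix a prime $\mathfrak q$ of $W$, with residue field $\lambda$. For $u\in\Delta$, put $S(u)=\Delta\cap W_{\mathfrak q}[u]$. Define an affine line $A_u\subset(\mathbb P^1_\lambda)^\Delta$ with parameter $s$ as follows. Its $u'$-coordinate is $\bar\alpha s+\bar\beta$ if $u'=\alpha u+\beta\in S(u)$, and is $\infty$ otherwise. The Gauss valuation for $u$ is centred at the generic point of $A_u$, so $A_u\subset Y_{\mathfrak q}$.

Conversely, each $y\in Y_{\mathfrak q}$ is the centre of a valuation ring $O\subset L(t)$ with $O\cap L=W_{\mathfrak q}$. The coordinates finite at $y$ are those in $O$. Suppose that $u,u'\in O$. After interchanging them, we have $u'=\alpha u+\beta$ with $\alpha\in W_{\mathfrak q}$. Then $\beta\in O\cap L=W_{\mathfrak q}$. So $\Delta\cap O$ is either empty or equal to some $S(u)$, and in the second case $y\in A_u$.

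Let $T_n\subset Y_{\mathfrak q}$ be the closed $\Gamma$-stable set where at most $n$ coordinates are finite. Then $T_0$ is the point $(\infty,\dots,\infty)$. With its reduced structure, $T_n\setminus T_{n-1}$ is the disjoint union of the distinct lines $A_u$ with $|S(u)|=n$.

*Step 2: for some $(L,\Delta)$, the rational map $Y\dashrightarrow\mathcal X_0$ is a morphism.* Suppose not. The indeterminacy loci form an inverse system of nonempty spectral spaces, so they contain a compatible system of points. Let $O\subset\bar K(t)$ be the union of the local rings at these points. It is local and contains the valuation ring of $\bar K$. For every coordinate $u$ over $\bar K$, it contains $u$ or $u^{-1}$.

We claim that $O$ is a valuation ring. Write $f\approx g$ if $f/g\in O^\times$. If every $t-a$ is equivalent to a constant, then so is every nonzero rational function, and the claim follows.

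Otherwise, fix $a$ such that $t-a$ is not equivalent to a constant. For $b\ne a$, put $u=(t-a)/(a-b)$. Then $u$ or $u^{-1}$ lies in the maximal ideal of $O$, and
$$t-b=(a-b)(1+u)=(t-a)(1+u^{-1}).$$
Thus every nonzero $f$ is equivalent to some $c(t-a)^n$. This is a constant or an integer power of a coordinate, so $f$ or $f^{-1}$ lies in $O$.

Properness now gives $\operatorname{Spec}O\to\mathcal X_0$. Since $\mathcal X_0$ is of finite type over $V$, the rational map is defined at one of the chosen points. This is a contradiction.

*Step 3: a quotient of finite type.* Fix $Y$ with a $\Gamma$-invariant morphism $g\colon Y\to\mathcal X_0$ as in Step 2. The ring $W$ need not be finite over $V$, so we construct a substitute for $Y/\Gamma$.

Choose finitely many $w_i\in W$ whose residues generate $\kappa(\mathfrak q)$ over $\kappa(\mathfrak q\cap V)$ for each of the finitely many primes $\mathfrak q$. These elements and the coordinates in $\Delta$ give a $V$-morphism $j\colon Y\to\mathbb P^N_V$ that is injective on geometric points. View the points of $\mathbb P^N$ as linear forms up to scalars. Multiplication of forms defines
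$$q\colon Y\to\mathcal X_0\times_V\mathbb P^{N'}_V,\qquad y\mapsto\Big(g(y),\ \prod_{\gamma\in\Gamma}j(\gamma y)\Big).$$
By unique factorization, the nonempty geometric fibres of $q$ are exactly the $\Gamma$-orbits.

Since $Y$ is universally closed over $V$, the map $q$ is universally closed. Its reduced image $\mathcal X$ is therefore integral and proper over $V$. The generic fibre of $\mathcal X$ is the graph of a morphism on $\mathbb P^1_L/\Gamma=\mathbb P^1_K$. Hence $\mathcal X$ is a model dominating $\mathcal X_0$.

Put $Z_n=q(T_n)$. Then $Z_0$ is the point on $\sigma$. The map
$$(T_n\setminus T_{n-1})/\Gamma\to Z_n\setminus Z_{n-1}$$
is proper and bijective on geometric points, so it is a finite universal homeomorphism. Its source is a disjoint union of schemes $\operatorname{Spec}\lambda[s]^G$, where $G$ is a finite group of $\kappa(\mathfrak p)$-automorphisms of $\lambda[s]$ and $\mathfrak p=\mathfrak q\cap V$.

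It remains to see that these are affine lines. Let $G_0\subset G$ be the subgroup acting trivially on $\lambda$. The polynomial $s_1=\prod_{\gamma\in G_0}\gamma(s)$ is $G_0$-invariant of degree $|G_0|$, so $\lambda[s]^{G_0}=\lambda[s_1]$. The group $G/G_0$ acts faithfully on $\lambda$ and preserves $\lambda+\lambda s_1$. Galois descent gives an invariant element $s_2\in(\lambda+\lambda s_1)\setminus\lambda$. Then $\lambda[s]^G=\lambda^G[s_2]$. ∎

## 5. Acyclicity

**Proposition 5.1.** *If $V\in\mathcal V$ has finite rank and $U\subset\mathbb P^1_V$ is a nonempty open subset, then $H^*(V)\cong H^*(U)$.*

*Proof.* Let $K=\operatorname{Frac}V$. Call a separated $V$-scheme $Z$ of finite type *null* if $H^*(\bar Z,\bar Z\setminus Z)=0$ for a proper $V$-scheme $\bar Z$ containing $Z$ as an open subscheme. Applying (P) to closures of graphs shows that this is independent of $\bar Z$ and invariant under finite universal homeomorphisms.

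*Step 1: $\mathbb A^1_K$ is null.* We induct on the rank of $V$.

First let $\mathfrak p\ne0$ and let $\kappa'/\kappa(\mathfrak p)$ be finite. The integral closure $V'$ of $V/\mathfrak p$ in $\kappa'$ lies in $\mathcal V$ and has smaller rank. It is the union of finite $V$-algebras $R$ with fraction field $\kappa'$. By (P), the groups $H^*(\mathbb P^1_R,\mathbb P^1_R\setminus\mathbb A^1_{\kappa'})$ do not depend on $R$. Their colimit vanishes by induction. So $\mathbb A^1_{\kappa'}$ is null as a $V$-scheme.

For a model $\mathcal X$, put $\partial\mathcal X=\mathcal X\setminus\mathbb A^1_K$. Suppose that $\mathcal X$ is cellular. Start with $\sigma$ and add the strata of the nongeneric fibres, beginning with the closed fibre. This filters $\partial\mathcal X$ by closed subsets with null differences. Hence $H^*(\partial\mathcal X,\sigma)=0$, and
$$H^*(\mathcal X,\partial\mathcal X)\cong H^*(\mathcal X,\sigma).$$
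The left side is independent of $\mathcal X$ by (P). By Proposition 4.1, Lemmas 3.1 and 3.2, and (1), the colimit over cellular models satisfies
$$H^*(V)\xrightarrow{\ \sim\ }\varinjlim H^*(\mathcal X)=H^*(K(t)).$$
Restriction to $\sigma$ is a left inverse of this isomorphism. So $\varinjlim H^*(\mathcal X,\sigma)=0$, which proves Step 1.

All fibres of $\mathbb A^1_V$ are now known to be null. Hence $\mathbb A^1_V$ is null, and $H^*(V)\cong H^*(\mathbb P^1_V)$.

*Step 2: open subsets.* We again induct on the rank. Put $N(U)=\operatorname{cone}(F(V)\to F(U))$ for nonempty $U$, and $N(\emptyset)=0$. As $\mathbb P^1_V$ is irreducible, $N$ satisfies Mayer–Vietoris, and hence Zariski descent [BG].

The stalks of $N$ over a nonmaximal prime $\mathfrak p$ are acyclic, by Lemma 3.1 and induction applied to $V_{\mathfrak p}\in\mathcal V$. The local ring at the generic point of the closed fibre is a valuation ring of $K(t)$. That stalk is acyclic by Lemma 3.1 and (1).

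So the cohomology sheaves of $N$ have nonzero stalks only at closed points. As the space is noetherian, they are direct sums of skyscraper sheaves. Therefore
$$H^*N(U)=\bigoplus_{y\in U}H^*N_y.$$
This vanishes for $U=\mathbb P^1_V$, and so it vanishes for all $U$. ∎

**Theorem 5.2.** *Let $M$ be a module.*

(a) *For $Y\in\mathrm{Sch}$ and a nonempty open $U\subset\mathbb P^1_k$, we have $H^*(Y,\widetilde M)\cong H^*(Y\times U,\widetilde M)$.*

(b) *For $X\in\mathrm{Sm}$, we have $H^0(X,\widetilde M)=M(X)$ and $H^i(X,\widetilde M)=0$ for $i>0$.*

*Proof.* (a) Every $V\in\mathcal V$ is a directed union of members of $\mathcal V$ of finite rank. To see this, intersect it with the relatively algebraically closed subfields of $\operatorname{Frac}V$ of finite transcendence degree over $k$. By Proposition 5.1, the map $I^\bullet\to I^\bullet(-\times U)$ is therefore a quasi-isomorphism on all stalks. Both sides are bounded below complexes of injective sheaves, so it is a homotopy equivalence.

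(b) Let $Z\subset X$ be smooth and closed of codimension $c\geq1$. We use the local construction from the proof of homotopy purity [MV].

Zariski locally, there is an étale map $X\to\mathbb A^{n-c}\times\mathbb A^c$ with $Z$ the preimage of $\mathbb A^{n-c}\times0$. From $X\times_{\mathbb A^n}(Z\times\mathbb A^c)$, remove the complement of the diagonal in $Z\times_{\mathbb A^{n-c}}Z$. The result is étale over both $X$ and $Z\times\mathbb A^c$, and both maps are isomorphisms over $Z$. By (N),
$$H^*(X,X\setminus Z)\cong H^*\big(Z\times\mathbb A^c,\ Z\times(\mathbb A^c\setminus0)\big).$$
The right side vanishes by (a) and Mayer–Vietoris, because every intersection of the coordinate opens covering $\mathbb A^c\setminus0$ is a product of copies of $\mathbb A^1$ and $\mathbb G_m$. Mayer–Vietoris on $X$ then gives $H^*(X)\cong H^*(X\setminus Z)$ globally.

Since $k$ is perfect, every proper closed subset has a stratification by smooth varieties. So $H^*(X)\cong H^*(X')$ for every dense open $X'$. By continuity $H^*(X)\cong H^*(k(X))$, and Lemma 3.1 applies. ∎

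## 6. Proof of Theorem 3

### The Euler characteristic

Let $h_U=\mathbb Z[\operatorname{Hom}_{\mathcal C}(-,U)]$. This is a projective module with $\operatorname{Hom}(h_U,M)=M(U)$. A *perfect complex* is a bounded complex of summands of finite sums of the $h_U$, up to quasi-isomorphism. It has a class in the Grothendieck group $K_0(\mathcal C)$ of finitely generated projective modules.

Call a bounded complex of sheaves $A$ *finite* if there are a perfect complex $\Psi A$ and a map $A\to\widetilde{\Psi A}$ inducing bijections
$$\operatorname{Hom}(\Psi A,N)\cong\operatorname{Hom}(A,\widetilde N)$$
for all bounded complexes of modules $N$. All maps here are in the derived categories. The complex $\Psi A$ is unique and functorial in $A$.

By the five lemma, finite objects are closed under cones, and $[\Psi A]$ is additive in triangles. They are closed under direct summands because idempotents of perfect complexes split. Theorem 5.2(b) says that $\mathbb Z[U]$ is finite for $U\in\mathrm{Sm}$, with $\Psi\mathbb Z[U]=h_U$.

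In fact $\mathbb Z[X]$ is finite for every $X\in\mathrm{Sch}$. By Lemma 2.1, there is a hypercover $X_\bullet\to X$ by smooth schemes of finite type, and $\mathbb Z[X_\bullet]$ resolves $\mathbb Z[X]$. Take $d>\dim X$ and let
$$A=(\mathbb Z[X_d]\to\dots\to\mathbb Z[X_0]).$$
This complex is finite. It lies in a triangle $A\to\mathbb Z[X]\to\mathcal K[d+1]$ for some sheaf $\mathcal K$. The second map is zero by Lemma 2.3. Hence $\mathbb Z[X]$ is a summand of $A$.

For a variety $X$ that is open in a proper scheme $\bar X$, put $\partial=\bar X\setminus X$ and
$$\chi(X)=[\Psi\mathbb Z[\bar X]]-[\Psi\mathbb Z[\partial]]\in K_0(\mathcal C).$$
By (2), this is independent of $\bar X$. If $Z\subset X$ is closed, we may use $Z\cup\partial$ as a compactification of $Z$. This gives $\chi(X)=\chi(Z)+\chi(X\setminus Z)$.

By Theorem 5.2(a), $\Psi\mathbb Z[X\times\mathbb P^1]\cong\Psi\mathbb Z[X]$. So $\chi(X\times\mathbb A^1)=0$ for proper $X$. Proper varieties generate $K_0(\mathrm{Var}_k)$ additively, and therefore $\chi$ vanishes on the ideal $(\mathbb L)$.

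### The trace

Let $f$ be an endomorphism of $U'$ in $\mathcal C$. Suppose that there are $i\colon U\to U'$ and $r\colon U'\to U$ with $ri=\mathrm{id}$ and $ir=f^m$ for all large $m$. Then $U$ is unique up to isomorphism, and we put $\operatorname{tr}(f)=\langle U\rangle$. If there is no such $U$, put $\operatorname{tr}(f)=0$.

We have $\operatorname{tr}(ba)=\operatorname{tr}(ab)$. Indeed, if $(i,r)$ works for $f=ba$, then $(ai,rb)$ works for $ab$:
$$rb\,ai=rf^{m+1}i=\mathrm{id},\qquad ai\,rb=(ab)^{m+1}.$$

Extend $\operatorname{tr}$ linearly to the linearization $\mathbb Z\mathcal C$, and then to square matrices by summing over the diagonal. The trace of an idempotent matrix depends only on the isomorphism class of its image. This gives a homomorphism $\operatorname{tr}\colon K_0(\mathcal C)\to\mathbb Z[\mathcal T]$ with $\operatorname{tr}[h_U]=\langle U\rangle$. The map $\mu=\operatorname{tr}\circ\chi$ proves Theorem 3(a).

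### The leading term

Let $\mathcal T_{<n}\subset\mathcal T$ consist of the retracts in $\mathcal C$ of varieties of dimension less than $n$.

**Lemma 6.1.** *If $X$ is irreducible of dimension $n$, then $\mu([X])-\langle X\rangle\in\mathbb Z[\mathcal T_{<n}]$.*

*Proof.* Suppose that $M$ vanishes on all smooth varieties of dimension less than $n$. We claim that $H^*(Y)=0$ when $\dim Y<n$, and that $H^*(Y)=H^*(k(Y))$ when $Y$ is integral of dimension $n$.

Assume vanishing in dimensions below $d$, where $d\le n$. By (P), the cohomology of a $d$-dimensional scheme is unchanged on passing to the disjoint union of its reduced components. It is also unchanged by modifying a component. Lemma 3.2 then gives $H^*(Y)=H^*(k(Y))$ for integral $Y$ of dimension $d$. This is zero if $d<n$, so the claim follows by induction.

Choose $\bar X$ integral. Let $D$ be either $\Psi\mathbb Z[\partial]$ or the cone of $h_{X_{\rm sm}}\to\Psi\mathbb Z[\bar X]$, represented by a bounded complex of finitely generated projectives. By the claim, $\operatorname{Hom}^\bullet(D,M)$ is acyclic for all such $M$.

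Let $J\subset\mathbb Z\mathcal C$ be the ideal spanned by the morphisms that factor through a variety of dimension less than $n$. The modules just considered are exactly the $\mathbb Z\mathcal C/J$-modules. Hence $D/JD$ is contractible.

The trace sends endomorphisms in $J$ into $\mathbb Z[\mathcal T_{<n}]$. Modulo that subgroup, it therefore descends to a trace on $\mathbb Z\mathcal C/J$. Thus $\operatorname{tr}[D]\in\mathbb Z[\mathcal T_{<n}]$ in both cases. ∎

**Lemma 6.2.** *Let $U\in\mathrm{Sm}$ be non-uniruled of dimension $n$. Suppose that $U$ is a retract in $\mathcal C$ of $U'$, where $\dim U'\le n$. Then $U$ and $U'$ are inseparably birational.*

*Proof.* For proper $X$, let $X(K)/R$ be the set of $K$-points modulo chains of $K$-morphisms from $\mathbb P^1_K$. By [AM, Theorem 6.2.1], $T\mapsto X(k(T))/R$ is a birational, $\mathbb A^1$-invariant presheaf on $\mathrm{Sm}$, and the evident map from $X$ is a map of presheaves.

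This construction is natural in $X$. Compatibility with pullback is clear for dominant maps. It is also clear for inclusions of smooth divisors, since a rational map to $X$ is defined at their generic points. After shrinking, every morphism in $\mathrm{Sm}$ is a composite of such maps.

Taking the colimit along Frobenius gives a presheaf on $\mathcal C$, natural in $X$:
$$R_X(T)=X(k(T)^{\rm perf})/R.$$

Put $K=k(U)^{\rm perf}$ and $K'=k(U')^{\rm perf}$. Let $X$ be an integral compactification of $U$, with generic point $\xi\in X(K)$. This point is alone in its $R$-equivalence class, because a nonconstant rational curve through it would make $X$ uniruled [Ko, IV.1.3].

Let $i\colon U\to U'$ and $r\colon U'\to U$ satisfy $ri=\mathrm{id}$. Represent $r^*[\xi]$ by $x\in X(K')$. Choose a proper integral $X'$ with $k(X')^{\rm perf}=K'$ and a morphism $g\colon X'\to X$ taking its generic point $\xi'\in X'(K')$ to $x$. Then
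$$g_*i^*[\xi']=i^*r^*[\xi]=[\xi].$$
So $\xi$ lifts to $X'(K)$. This gives a point $y\in X'$ with $k(X)\subset\kappa(y)\subset K$. Since $\dim X'\le n$, the point $y$ is generic. Hence $K'\cong K$. ∎

By Lemma 6.2, the map $\mathcal N_n\to\mathcal T$ is injective. Its image is disjoint from $\mathcal T_{<n}$ and contains the class of no uniruled $n$-fold. Define $\nu_n$ to be $\mu$ followed by the projection onto $\mathbb Z[\mathcal N_n]$. Stratifying a variety into irreducible pieces and applying Lemma 6.1 proves Theorem 3(b). ∎

## 7. Elements of the annihilator

We use a standard consequence of spreading out [NS]. If two varieties over a base variety have fibres with equal classes over every residue field, then they have equal classes.

The next identity is due to Shinder–Zhang [SZ], with $\mathbb L^4$ in place of $\mathbb L$, and to Lin–Shinder [LS]. We include a proof valid over every field. The second count below is that of [SZ].

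**Lemma 7.1.** *Let $C$ be a smooth projective curve of genus one over a field $K$, with a line bundle $\Lambda$ of degree $5$. Then $\mathbb L([C]-[\operatorname{Pic}^2C])=0$.*

*Proof.* If $K$ is finite, both curves have rational points and are isomorphic. Assume that $K$ is infinite.

Embed $C$ in $\mathbb P^4=\mathbb P(H^0(\Lambda)^\vee)=\mathbb P\operatorname{Ext}^1(\Lambda,\mathcal O)$. Choose a $K$-point off the secant variety, and let $0\to\mathcal O\to\mathcal E\to\Lambda\to0$ be the corresponding extension. A line subbundle of degree at least $3$ would put the extension class in the span of a divisor of degree at most $2$. So $\mathcal E$ is geometrically stable.

By stability and Riemann–Roch, $\mathcal E$ is globally generated and $H=H^0(\mathcal E)$ has dimension $5$. Also $\dim\operatorname{Hom}(N,\mathcal E)=1$ for every line bundle $N$ of degree $2$.

Let $\beta\colon\bigwedge^2H\to H^0(\Lambda)$ be the wedge product, and put $\beta_\theta=\theta\circ\beta$ for $\theta\in\mathbb P^4$. If $\theta\in C$, then $\beta_\theta$ has rank $2$. We show that otherwise it has rank $4$. Work over an algebraically closed field. Let $0\ne s\in\ker\beta_\theta$, and let $D$ be its zero divisor, so that $\deg D\le2$.

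- If $D\neq0$, then $s\wedge H=H^0(\Lambda(-D))$, so $\theta$ lies in the span of $D$. Since $\theta\notin C$, we have $\deg D=2$. Distinct secant lines meet only on $C$, because divisors of degree at most $4$ impose independent conditions on $\Lambda$. So $\theta$ determines $D$, and hence $s$ up to a scalar.
- If $D=0$, then $\theta$ is the class of the extension defined by $s$. As $\mathcal E$ is simple, this again determines $s$ up to a scalar.

Thus $\mathbb P(\ker\beta_\theta)$ is finite, and the rank is $4$.

Let $G\subset\mathrm{Gr}(2,H)$ be the locus of planes on which $\beta$ vanishes. Such a plane is $H^0(N)$ for a line subbundle $N\subset\mathcal E$ of degree $2$. The morphism $\operatorname{Pic}^2C\to G$ sending $N$ to the image of $H^0(N)\otimes\operatorname{Hom}(N,\mathcal E)$ is therefore bijective on points over every extension of $K$. Hence $[G]=[\operatorname{Pic}^2C]$. Put $\delta=[C]-[G]$.

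First count the pairs $(\theta,[s])$ with $s\in\ker\beta_\theta$. If $s\wedge-\colon H/\langle s\rangle\to H^0(\Lambda)$ has kernel of dimension $c$, the fibre over $[s]$ is $\mathbb P^c$. Its class is $1+\mathbb L[\mathbb P^{c-1}]$, and $\mathbb P^{c-1}$ parametrizes the planes in $G$ containing $s$. The two projections give
$$[\mathbb P^4]+(\mathbb L+\mathbb L^2)[C]=[\mathbb P^4]+\mathbb L(1+\mathbb L)[G].$$

Next count the pairs $(\theta,\Pi)\in\mathbb P^4\times\mathrm{Gr}(2,H)$ with $\beta_\theta|_\Pi\ne0$. The fibre over $\theta$ has class $\mathbb L^6$ in rank $2$. In rank $4$ it has class $\mathbb L^2([\mathrm{Gr}(2,4)]-[\mathrm{LG}(2,4)])=\mathbb L^6+\mathbb L^4$. Therefore
$$(\mathbb L^6+\mathbb L^4)[\mathbb P^4]-\mathbb L^4[C]=\mathbb L^4([\mathrm{Gr}(2,5)]-[G]).$$

Since $[\mathrm{Gr}(2,5)]=(1+\mathbb L^2)[\mathbb P^4]$, we obtain $\mathbb L^4\delta=0$. The first count gives $\mathbb L\delta=-\mathbb L^2\delta$. Hence $\mathbb L\delta=-\mathbb L^4\delta=0$. ∎

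Let $E$ be an elliptic curve with a rational point $P$ of order $5$. Call $(E,P)$ *rigid* if $\varphi(P)=cP$ implies $c\equiv\pm1\pmod5$ for every geometric purely inseparable self-isogeny $\varphi$. Automorphisms are included.

**Lemma 7.2.** *There are infinitely many rigid pairs over $\mathbb Q$, and for each $p$ over finite fields of characteristic $p$, whose curves are pairwise geometrically non-isogenous.*

*Proof.* Over $\mathbb Q$, take $y^2+(1-\ell)xy-\ell y=x^3-\ell x^2$ with $\ell$ prime. The point $(0,0)$ has order $5$. The curve has multiplicative reduction at $\ell$, so its geometric automorphisms are $\pm1$. Choose each successive $\ell$ to be a prime of good reduction for the earlier curves. The curves are then geometrically non-isogenous.

In characteristic $p$, let $q=p^r$ with $r$ odd. Consider the integers $a$ with
$$|a|\le2\sqrt q,\qquad p\nmid a,\qquad a\equiv q+1\pmod 5.$$
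Each is the Frobenius trace of an ordinary curve $E/\mathbb F_q$ [Wa, Theorem 4.1], and $E(\mathbb F_q)$ contains a point $P$ of order $5$.

The Frobenius $\pi$ generates the $r$-th power of a prime above $p$ in the imaginary quadratic field $\mathbb Q(\pi)$. So for fixed $r$, a given field occurs for at most six values of $a$. The number of values of $a$ tends to infinity with $r$, and so infinitely many fields occur. Choose one curve for each such field other than $\mathbb Q(i)$ and $\mathbb Q(\sqrt{-3})$. These curves are geometrically non-isogenous and have automorphism group $\{\pm1\}$.

If $\varphi$ is purely inseparable of degree $p^m$, then $\varphi^r$ and $\pi^m$ are purely inseparable of the same degree. Hence $\varphi^r=\pm\pi^m$. So $\varphi(P)=cP$ implies $c^r\equiv\pm1\pmod 5$. As $r$ is odd, $c\equiv\pm1$. ∎

### Proof of Theorem 1

Take two of these pairs, $(E,P)$ and $(B,Q)$, in the characteristic of $k$. They are defined over a common field $k_0$, which is $\mathbb Q$ or a finite field. Put
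$$A=(E\times B)/\langle(P,Q)\rangle,\qquad A'=(E\times B)/\langle(2P,Q)\rangle.$$
Both are $E$-torsors over $B/\langle Q\rangle$. The image of $0\times B$ in $A$ is a multisection of degree $5$. The map $(e,b)\mapsto(2e,b)$ identifies $A'$ with the pushout of $A$ along multiplication by $2$ on $E$. Thus if $C$ is a fibre of $A$, the corresponding fibre of $A'$ is $\operatorname{Pic}^2C$. Lemma 7.1 gives
$$\mathbb L([A]-[A'])=0.$$

We claim that $A$ and $A'$ are not inseparably birational over $\bar k$. Otherwise there is a purely inseparable dominant rational map from $A$ to every sufficiently high Frobenius twist of $A'$, and hence to $A'$ itself. Up to translation, it is a purely inseparable isogeny $\varphi\colon A\to A'$.

The curves $E$ and $B$ embed in both surfaces. They are not isogenous, so $\varphi$ restricts to purely inseparable self-isogenies of each. Since $P+Q=0$ in $A$, we get
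$$(\varphi P,\varphi Q)=c\,(2P,Q)$$
for some $c$. Rigidity gives both $2c\equiv\pm1$ and $c\equiv\pm1\pmod 5$, which is impossible.

Divide the pairs from Lemma 7.2 into disjoint couples, obtaining surfaces $A_i,A_i'$. Surfaces with different indices are not isogenous. Abelian varieties are not uniruled. So all the $A_i$ and $A_i'$ define distinct elements of $\mathcal N_2$ over $\bar k$.

Let $k_i\subset\bar k$ be the compositum of $k$ and the field $k_0$ used for the $i$-th couple. Let $S_i,S_i'$ be the base changes of $A_i,A_i'$ to $k_i$, regarded as $k$-varieties. Then $\mathbb L([S_i]-[S_i'])=0$.

In characteristic zero, $k_i=k$. In characteristic $p$, the components of $(S_i)_{\bar k}$ are Frobenius twists of $A_i$, so they are inseparably birational to $A_i$. The same holds for $S'_i$ and $A'_i$. Thus base change to $\bar k$, followed by $\nu_2$, sends $[S_i]-[S_i']$ to $[k_i:k]\,(A_i-A_i')$. These elements of $\mathbb Z[\mathcal N_2]$ are linearly independent. ∎

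## 8. Consequences

### Proof of Theorem 2

Put $S=S_1$ and $S'=S_1'$. For no $m$ are $S\times\mathbb A^m$ and $S'\times\mathbb A^m$ birational. Otherwise, taking Albanese varieties would make a geometric component of $S$ isomorphic to one of $S'$, which was excluded above.

(a) The class $[S\times\mathbb A^{n-2}]-[S'\times\mathbb A^{n-2}]$ lies in $\ker\psi_n$. It is nonzero because taking birational classes of $n$-dimensional components defines a homomorphism on $K_0(\mathrm{Var}_k^{\le n})$.

(b) Write the element as $[X_0]-[Y_0]$, and choose $N\ge1$ larger than both dimensions. Put
$$X=X_0\sqcup(S\times\mathbb A^N),\qquad Y=Y_0\sqcup(S'\times\mathbb A^N).$$
Then $[X]-[Y]=[X_0]-[Y_0]$. A piecewise isomorphism between $X\times\mathbb A^m$ and $Y\times\mathbb A^m$ would make their unique top-dimensional components birational, which is impossible.

(c) The group $K_0(\mathrm{Var}_k)$ is the group completion of the monoid of piecewise isomorphism classes. So two varieties with the same class become piecewise isomorphic after adding a common variety $Z$. Any $Z$ is piecewise isomorphic to a closed subvariety of some $\mathbb A^N$ with $N\geq 1$, so we may take $Z=\mathbb A^N$.

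Apply this to $X\sqcup(S\times\mathbb A^1)$ and $Y\sqcup(S'\times\mathbb A^1)$. Put $X'=S\sqcup\mathbb A^{N-1}$ and $Y'=S'\sqcup\mathbb A^{N-1}$. Theorem 1 gives $[X']\neq[Y']$ and $[X'\times\mathbb A^1]=[Y'\times\mathbb A^1]$. ∎

### Proof of Corollary 4

We may assume that $k$ is algebraically closed. Suppose that such a polynomial exists, of degree $m$. Then the Hankel determinant $\det([\mathrm{Sym}^{n+i+j}X])_{0\le i,j\le m}$ vanishes for large $n$. That is,
$$\sum_{w}\operatorname{sgn}(w)[X_w]=0,\qquad X_w=\prod_{i=0}^m\mathrm{Sym}^{n+i+w(i)}X, \tag{4}$$
where $w$ runs over the permutations of $\{0,\dots,m\}$. The $X_w$ are irreducible and all have the same dimension $e$.

Fix a place of $\bar{\mathbb Q}$ above $p$. For a geometrically irreducible $d$-fold $Y$ over $\mathbb F_q$, let $\rho(Y)$ count the Frobenius eigenvalues on $H^d_c(Y_{\bar{\mathbb F}_p},\mathbb Q_\ell)$ that have weight $d$ and are units at this place. By Deligne [De], the eigenvalues on $H^i_c$ are algebraic integers of weight at most $i$, and they are divisible by $q$ if $i>d$.

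The localization sequence now shows that $\rho$ is unchanged on passing to a dense open subset. So it is an inseparable birational invariant. The Künneth formula shows that it is multiplicative. It vanishes on uniruled varieties, because $\rho(\mathbb P^1)=0$ and $H^*_c$ injects under finite flat covers.

Put $r=\rho(X)=\rho(C)^2\ge4$. Taking symmetric group invariants gives
$$\rho(\mathrm{Sym}^nX)=\binom{n+r-1}{r-1}=\prod_{s=1}^{r-1}\frac{n+s}{s}.$$
So no $X_w$ is uniruled. The number $n+s+i+w(i)$ is the average of $n+s+2i$ and $n+s+2w(i)$. The arithmetic–geometric mean inequality therefore gives $\rho(X_w)>\rho(X_{\rm id})$ for $w\ne\mathrm{id}$.

Uniruledness and inseparable birationality descend from $k$ to $\bar{\mathbb F}_p$ by specialization. So when we apply $\nu_e$ to (4), the class of $X_{\rm id}$ has coefficient $1$. This is a contradiction. ∎
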